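\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\dlog}{d\log}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Birational classification of log Calabi--Yau $3$-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14E05, 14J32; Secondary 14E30, 14F22.}

\begin{abstract}
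We classify log Calabi--Yau $3$-folds of index one and coregularity zero up to crepant birational equivalence, with the exception of a bounded family. Each remaining pair has a canonical fibration. It is determined either by a log Calabi--Yau surface with a Brauer class or by a rational surface over $\cc(t)$ with a volume form, and all such data occur. To prove this, we show in every dimension that a log Calabi--Yau pair over a function field extends to a projective log Calabi--Yau pair whenever one of its log canonical places does. We also disprove two boundedness conjectures of Enwright, Figueroa, and Moraga.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A log Calabi--Yau pair $(X,B)$ of index one carries a volume form with poles along $B$, and crepant birational maps are those that preserve this form up to a scalar. A basic problem is to classify pairs up to such maps. For surfaces of coregularity zero there is a single class, that of $(\pp^2,\Sigma^2)$, where $\Sigma^n$ denotes the toric boundary of $\pp^n$ \cite[Proposition 1.3]{GHK15}.

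In dimension three, toric models have been constructed on $\pp^3$ and on many smooth Fano $3$-folds \cite{Duc24,LMV24}, while other pairs are not even rational \cite{Kal20}. The birational complexity $c_{\rm bir}$ of Mauri and Moraga \cite{MM24} measures how far a class is from the toric one. Moraga proved that it takes the values $0$, $2$, and $3$ on $3$-folds of index one and coregularity zero \cite{Mor24}, and pairs of complexity two were studied further in \cite{MY24}. These results do not say what the non-toric classes are, or when two pairs lie in the same class.

In this article, we answer both questions outside a bounded family. Let $\mathcal{C}$ be the set of crepant birational classes of complex log Calabi--Yau $3$-folds of index one and coregularity zero. We describe $\mathcal{C}$ by two kinds of two-dimensional data.

\begin{definition}\label{def:conic-datum}
A \emph{conic datum} $(Z,B_Z,\beta)$ consists of a log Calabi--Yau surface $(Z,B_Z)$ of coregularity zero with $2(K_Z+B_Z)\sim 0$, and a class $\beta\in\Br(\cc(Z))$ that is split by the index one cover. We identify data related by a crepant birational map preserving $\beta$. Write $-2B_Z=\dv(a\eta^2)$, with $a$ a function and $\eta$ a $2$-form, and write $\beta=(a,b)$. The associated volume form is
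\begin{equation}\label{eq:conic}
\omega=\eta\wedge\frac{du}{v}\qquad\text{on the $3$-fold}\qquad u^2-av^2=b.
\end{equation}
A pencil of rational curves on $Z$ is \emph{light} if, after resolving its base points, a general member misses the negative part of the log pull-back of $B_Z$ and meets the ramification curve of $\beta$ in at most seven points. The datum is \emph{primitive} if it has no light pencil.
\end{definition}

\begin{definition}\label{def:surface-datum}
A \emph{surface datum} $(V,\omega)$ consists of a smooth projective geometrically rational surface $V$ over $\cc(t)$ with $K_V^2>0$, and a rational $3$-form $\omega$ on its total space, such that:
\begin{enumerate}
\item the divisor of $\omega$ on $V$ is $-B_V$, where $B_V$ is a smooth or nodal curve, and
\item the residue of $\omega$ along some component of $B_V$ is, up to a scalar, $\dlog x\wedge\dlog y$ for suitable generators $x,y$ of its function field over $\cc$.
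\end{enumerate}
We identify data related by a birational map, over an automorphism of $\cc(t)$, that preserves $\omega$ up to a scalar.
\end{definition}

Our first theorem is the classification. Bounded sets are defined in Subsection~\ref{subsec:bounded}. A bounded subset of $\mathcal{C}$ is represented by a log bounded family of log Calabi--Yau pairs.

\begin{theorem}\label{thm:classification}
The volume form of every conic datum and of every surface datum defines a class in $\mathcal{C}$. The resulting map
\[
\{\text{primitive conic data}\}\sqcup\{\text{surface data}\}\longrightarrow\mathcal{C}
\]
becomes a bijection after removing a bounded subset from each side.
\end{theorem}

Both sides are unbounded (see Example~\ref{ex:two}), unlike in the case of rationally connected klt Calabi--Yau pairs of fixed index \cite{HJ22}. We do not make the exceptional family explicit. It contains the pairs on terminal Fano $3$-folds, and we do not decide which of its members are equivalent.

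The injectivity in Theorem~\ref{thm:classification} comes from the following rigidity statement. A \emph{Mori model} is a terminal $\qq$-factorial log Calabi--Yau crepant model together with a Mori fiber space structure.

\begin{theorem}\label{thm:fibration}
Outside a bounded subset of $\mathcal{C}$, the fibration $X\dashrightarrow Z$ given by the datum of $(X,B)$ is canonical. It factors through the base of every Mori model of $(X,B)$, and every crepant birational self-map of $(X,B)$ descends to $Z$.
\end{theorem}

Here $Z=\pp^1$ for a surface datum, and in that case we let $B_Z$ be the discriminant of the canonical bundle formula. The next theorem reads the birational complexity off the base.

\begin{theorem}\label{thm:complexity}
Let $(X,B)$ be given by a primitive conic datum, or by a surface datum in which $V$ is a del Pezzo surface of Picard rank one and degree at most three. Outside a bounded set of data, we have $c_{\rm bir}(X,B)=2$ if some log Calabi--Yau crepant model of $(Z,B_Z)$ has a crepant contraction to $(\pp^1,\Sigma^1)$, and $c_{\rm bir}(X,B)=3$ otherwise.
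\end{theorem}

The data involve no bound on the ramification of $\beta$, and none on the way $V$ depends on $t$. That they all occur follows from the next theorem, which holds in every dimension. A \emph{log Calabi--Yau model over $Z$} of a form $\omega$ is a projective log Calabi--Yau pair $(X,-\dv_X\omega)$ on which the given map to $Z$ is a morphism.

\begin{theorem}\label{thm:extension}
Let $Z$ be a normal projective variety and let $(V,B_V)$ be a geometrically connected log Calabi--Yau pair over $\cc(Z)$. Let $\omega$ be a rational top form on the total space whose divisor on $V$ is $-B_V$, and let $S$ be a log canonical place of $(V,B_V)$. Then $\omega$ has a log Calabi--Yau model over $Z$ if and only if its residue along $S$ does.
\end{theorem}

Finally, we turn to the toric class itself. Enwright, Figueroa, and Moraga conjectured that, in each dimension, pairs of index one and birational complexity zero have bounded torus exceptional degree $\mathcal{T}$, and that their underlying varieties are affinely bounded \cite[Conjectures 1.6 and 1.9]{EFM24}. They proved both statements for surfaces. We recall the definitions in Section~\ref{sec:zero}.

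\begin{theorem}\label{thm:efm}
Both conjectures fail in every dimension $n\geq 3$. In dimension three, $\mathcal{T}(X,B)$ is unbounded even among pairs of index one and birational complexity zero with $X$ smooth and $X\setminus B$ affine.
\end{theorem}

Our rigidity arguments rest on the volume preserving Sarkisov program of Corti and Kaloghiros \cite{CK16}, which was applied to explicit pairs in \cite{ACM23}. The principle that a large discriminant forces rigidity is due to Iskovskikh and Sarkisov \cite{Isk96,Sar82}. Without a boundary, birational boundedness of certain non-rigid conic bundles was observed by Prokhorov and Shokurov \cite[\S 11]{PS26}. Lemma~\ref{lem:threshold} is a version of the comparison of discriminants used by Fujino and Gongyo \cite{FG14}. Proposition~\ref{prop:pencils} is in the spirit of the minimal model program for orders \cite{CI05}, and the first counterexample in Theorem~\ref{thm:efm} adapts the method of Artin and Mumford \cite{AM72}.

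\section{Preliminaries}

In this section, we fix the language and collect some lemmas. We work over $\cc$ and follow \cite{Kol13} for singularities of pairs.

\subsection{Volume forms}
In this subsection, we translate crepant birational geometry into the language of forms.

A \emph{volume form} $(F,\omega)$ is a function field with a nonzero top differential, taken up to a scalar. For a normal model $W$ of $F$ we put $B_W:=-\dv_W\omega$, with positive and negative parts $B_W^+$ and $B_W^-$. The log discrepancy of a prime divisor $E$ on a model of $F$ is $A(E):=1+\ord_E\omega$. We say that $\omega$ is \emph{lc} if $A\geq 0$, and that $E$ is an \emph{lc place} if $A(E)=0$. A projective model $X$ is a \emph{log Calabi--Yau model} if $\omega$ is lc and $B_X\geq 0$. Crepant birational classes of log Calabi--Yau pairs of index one are the same as isomorphism classes of volume forms that have such a model.

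We write $\omega_S$ for the residue along an lc place $S$. We use the following facts.
\begin{enumerate}
\item[(F1)] If $\omega$ has a log Calabi--Yau model, then so does $\omega_S$, with the same coregularity. This follows from adjunction on a dlt model and \cite[Theorem 4.40]{Kol13}.
\item[(F2)] A log Calabi--Yau pair of coregularity zero is rationally connected \cite{KX16}. If it is dlt of dimension at least two, then $\lfloor B\rfloor$ is connected \cite[Proposition 4.37]{Kol13}.
\end{enumerate}

The \emph{complexity} is $c(X,B):=\dim X+\dim\Cl(X)_\qq-|B|$, where $|B|$ is the sum of the coefficients. The birational complexity is its minimum over log Calabi--Yau models. If $B$ is reduced and $U=X\setminus B$, the localization sequence gives
\begin{equation}\label{eq:complexity}
c(X,B)=\dim X-\operatorname{rank}\big(\mathcal{O}(U)^*/\cc^*\big)+\dim\Cl(U)_\qq.
\end{equation}

\subsection{Degenerate divisors}
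In this subsection, we record a small variant of \cite[Theorem 1.8]{Bir12}.

\begin{lemma}\label{lem:contract}
Let $(W,\Delta)$ be log smooth with $\Delta$ reduced, let $W\to Z$ be a projective contraction, and assume $K_W+\Delta\sim_{\qq,Z}N\geq 0$. Assume further that:
\begin{enumerate}
\item the horizontal components of $N$ are contracted by a birational morphism from the generic fiber to a normal projective variety, and
\item every prime divisor of $Z$ is dominated by a prime divisor not contained in $N$.
\end{enumerate}
Then some $(K_W+\Delta)$-MMP over $Z$ terminates, and it contracts exactly the components of $N$.
\end{lemma}

\begin{proof}
Run the MMP with scaling of an ample divisor. Only components of $N$ can be contracted. As in the proof of \cite[Theorem 1.8]{Bir12}, after finitely many steps the transform $N'$ of $N$ is a limit of divisors that are movable over $Z$. By (1), the restriction of $N$ to the generic fiber is its own negative part in the $\sigma$-decomposition of \cite{Nak04}. The steps of the MMP preserve this property, so $N'$ is vertical. By (2), it is very exceptional over $Z$. Hence $N'=0$ by \cite[Lemma 3.3]{Bir12}.
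\end{proof}

\subsection{Bounded sets}\label{subsec:bounded}
In this subsection, we define boundedness for forms and for data.

A set of triples $(F,\omega,L)$, with $L$ a subfield of $F$, is \emph{bounded} if there is an integer $d$ with the following property. Each $F$ is the function field of a hypersurface of degree at most $d$, on which $\omega$ and generators of $L$ are given by rational expressions of degree at most $d$. Equivalently, the triples are birational to fibers of a family of finite type. The same definition applies with no subfield or with two subfields. A datum is regarded as a triple with $L=\cc(Z)$ or $L=\cc(t)$.

We freely use \emph{spreading out}. A construction on the geometric generic fiber of a family extends to a dense open set after a finite base change, and then Noetherian induction applies.

\begin{lemma}
A bounded subset of $\mathcal{C}$ is represented by a log bounded set of log Calabi--Yau pairs.
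\end{lemma}

\begin{proof}
We may assume that our classes form a dense set of fibers in a log smooth family $(W,B_W)$ over an irreducible base. On these fibers $\kappa(K_W+B_W^+)=0$. By semicontinuity, the same holds on the geometric generic fiber. By log abundance \cite{KMM94}, that fiber has a minimal model on which $K_W+B_W^+\sim B_W^-$ becomes semiample. Thus $B_W^-$ is contracted, and we spread out the resulting model.
\end{proof}

\subsection{Sarkisov links}
In this subsection, $(F,\omega)$ denotes a member of $\mathcal{C}$.

\begin{definition}
A subfield $L\subset F$ is a \emph{conic structure} if $F$ is the function field of a smooth conic over $L$ on which $\omega$ has no zeros. It is a \emph{surface structure} if $F$ is the function field of a smooth projective geometrically rational surface $V$ over $L$, with $K_V^2>0$, on which $\omega$ has no zeros.
\end{definition}

By (F1), (F2), and \cite[Proposition 1.3]{GHK15}, a surface structure gives a surface datum. If $X\to Z$ is a Mori model with $\dim Z>0$, then its \emph{base field} $\cc(Z)$ is a structure of one of the two kinds. We use three known results.
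\begin{enumerate}
\item[(F3)] Every log Calabi--Yau model is dominated by a terminal $\qq$-factorial one. Any two Mori models are joined by a chain of Sarkisov links in which all the $3$-folds are terminal $\qq$-factorial log Calabi--Yau models \cite{CK16}.
\item[(F4)] Fano $3$-folds with canonical singularities are bounded \cite{KMMT00}.
\item[(F5)] Let $V\to\pp^1$ be a relatively minimal conic bundle over a perfect field with $\delta$ singular geometric fibers, so that $K_V^2=8-\delta$. If $\delta\geq 8$, then every minimal surface birational to $V$ is obtained from it by elementary transformations. In particular, it is a conic bundle with singular fibers over the same points. A del Pezzo surface of Picard rank one and degree at most three is not birational to a conic bundle \cite{Isk96}.
\end{enumerate}
A link from $X\to Z$ to $X'\to Z'$ has a \emph{base} $T$, onto which both $Z$ and $Z'$ contract.

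\begin{lemma}\label{lem:links}
Consider a link from $X\to Z$ with base $T$, as in {\rm (F3)}.
\begin{enumerate}
\item If $\dim T=1$, then $\cc(T)$ is a surface structure.
\item The triples $(F,\omega,\cc(Z))$ arising from links with $\dim T=0<\dim Z$ form a bounded set $\mathcal{B}_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The link contains a row $Y_0,\dots,Y_r$ of varieties of Picard rank two over $T$, joined by flips, flops, and inverse flips. The left ray of $Y_0$ and the right ray of $Y_r$ are $K$-negative. Let $Y$ be the first variety whose right ray is not $K$-positive. Its left ray is $K$-negative. So $-K_Y$ is nef and big over $T$, and the anticanonical morphism $Y\to\overline{Y}$ over $T$ contracts no divisor. If $\dim T=1$, the generic fiber of $Y\to T$ is therefore a smooth del Pezzo surface. This proves (1).

In case (2) we have $X=Y_0$, and $\overline{Y}$ is a terminal Fano $3$-fold. By (F4), a fixed multiple of $-K_{\overline{Y}}$ embeds it with bounded degree. The divisor $B_{\overline{Y}}$ is anticanonical, so $\omega$ is bounded as well. It remains to bound the fibration.

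Suppose $Z$ is a curve. On a common resolution with maps $p$ and $q$ to $X$ and $Y$, the divisor $p^*(-K_X)-q^*(-K_Y)$ is effective by the negativity lemma. Comparing volumes on a general fiber $\Gamma$, we see that the image of $\Gamma$ in $\overline{Y}$ has anticanonical degree at most $K_\Gamma^2\leq 9$. So the pencil has bounded degree.

Suppose $Z$ is a surface. A general fiber lies in the smooth locus and in the locus where $X\dashrightarrow\overline{Y}$ is an isomorphism. It is thus a smooth rational curve in $\overline{Y}$ of anticanonical degree two with trivial normal bundle. Hence $X\to Z$ is birational to the universal family over a component of the Hilbert scheme of such curves. These components form a bounded family.
\end{proof}

\section{Extension from the generic fiber}

In this section, we prove Theorem~\ref{thm:extension}. We keep its notation $Z$, $V$, $\omega$, and $S$. First, we prove two lemmas.

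Let $P$ be a divisorial valuation of $\cc(Z)$. A divisor $E$ is \emph{over $P$} if its valuation restricts to $m(E)\ord_P$ with $m(E)>0$. Every divisor that is not horizontal is over some $P$. We put
\[
\gamma(\omega,P):=\inf\{A(E)/m(E)\mid E\text{ is over }P\}.
\]

\begin{lemma}\label{lem:threshold}
We have $\gamma(\omega,P)=\gamma(\omega_S,P)$, and both infima are attained.
\end{lemma}

\begin{proof}
Replace $Z$ by a smooth model on which $P$ is a divisor. Let $f\colon W\to Z$ be a smooth model containing $S$, whose generic fiber dominates $V$, and on which the union of $B_W$ and $f^*P$ has simple normal crossings. Shrink $Z$ around the generic point of $P$ so that all vertical components of these divisors dominate $P$.

Let $\gamma$ be the minimum of $A(E)/m(E)$ over the components of $f^*P$. Then $(W,B_W+\gamma f^*P)$ is sub-lc, so $\gamma=\gamma(\omega,P)$. Let $\Delta$ be the horizontal part of $B_W^+$ plus the reduced divisor $f^{-1}(P)$. The divisor
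\[
N:=\Delta-B_W-\gamma f^*P
\]
is effective and omits a component of $f^*P$. Its horizontal part is exceptional over $V$. By Lemma~\ref{lem:contract}, we obtain a dlt model $f'\colon (W',\Delta')\to Z$ with $\Delta'=B_{W'}+\gamma f'^*P$.

The divisor $S$ is a component of $\Delta'$, so adjunction gives $\gamma(\omega_S,P)\geq\gamma$. Since $S$ surjects onto $Z$, it contains a prime divisor $Q$ dominating $P$. This $Q$ lies on a component $E$ of $f'^*P$, and $E\subset\Delta'$. By the dlt property, $\Delta'=S+E$ has simple normal crossings at the generic point of $Q$. Hence $m(Q)=m(E)$ and $A(Q)=A(E)=\gamma\,m(E)$.
\end{proof}

The next lemma does not involve $S$.

\begin{lemma}\label{lem:choice}
Assume that $\omega$ is lc. For each prime divisor $P\subset Z$, let $E_P$ be a divisor over $P$ with $A(E_P)\leq 1$, and assume that all but finitely many $E_P$ lie on one model. Then there is a log Calabi--Yau model $X$ over $Z$ containing all the $E_P$, such that every prime divisor of $X\setminus B_X$ is a divisor of $V$ or one of the $E_P$.

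In particular, if $Z=\pp^1$ and $\omega$ has a log Calabi--Yau model, then it has one over $Z$.
\end{lemma}

\begin{proof}
Take a smooth projective model $W\to Z$ that contains all the $E_P$ and whose generic fiber dominates $V$. As $V$ is geometrically irreducible, only finitely many prime divisors $G_i\subset W$ are neither divisors of $V$ nor among the $E_P$. Let $\Delta$ be the reduced union of $B_W^+$ and the $G_i$. After blowing up, we may assume that $(W,\Delta)$ is log smooth. Then $K_W+\Delta\sim\sum A(G_i)G_i$, and Lemma~\ref{lem:contract} gives the required model.

For the last statement, fix a log Calabi--Yau model, and let $E_P$ be a component of the corresponding member of the pencil on it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
If $\omega$ has a log Calabi--Yau model over $Z$, we extract $S$ on a dlt modification and apply adjunction.

Conversely, let $S'\to Z$ be a log Calabi--Yau model of $\omega_S$. Horizontal divisors have $A\geq 0$ because $(V,B_V)$ is lc. The other divisors have $A\geq 0$ by Lemma~\ref{lem:threshold}. So $\omega$ is lc.

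Let $P\subset Z$ be a prime divisor, and let $Q\subset S'$ be a prime divisor dominating it. Then $A(Q)\leq 1$. Choose a log resolution $f\colon W\to Z$ of $\dv\omega$ and of the preimage of $P$, such that $S$ is a divisor on $W$ and $Q$ is a divisor on $S$. Then $Q$ is a component of the transversal intersection of $S$ with a divisor $E_P$ over $P$, and
\begin{equation}\label{eq:choice}
A(E_P)=A(Q)\leq 1.
\end{equation}
We need this construction for only finitely many $P$. Indeed, on a fixed model $\omega$ has no zeros over the generic points of all the other prime divisors of $Z$. Lemma~\ref{lem:choice} finishes the proof.
\end{proof}

\section{Geometry of conic structures}

In this section, we identify conic structures with conic data. Then we show that two pencils of bounded degree force boundedness.

We start with a local computation. Let $a,b$ be regular functions on a smooth base, and assume that the conic bundle $\pi\colon\{u^2-av^2=bw^2\}\to Z$ is normal. By the Poincar\'e residue formula, the form \eqref{eq:conic} satisfies
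\begin{equation}\label{eq:divisor}
\dv\omega=\pi^*\dv(a\eta)-\{w=0\}.
\end{equation}

\begin{lemma}\label{lem:conic}
Formula \eqref{eq:conic} gives a bijection between conic data and isomorphism classes of triples $(F,\omega,L)$, where $(F,\omega)\in\mathcal{C}$ and $L$ is a conic structure. The form attached to $(Z,B_Z,\beta)$ has a log Calabi--Yau model over $Z$.
\end{lemma}

\begin{proof}
Put $\theta:=a\eta^2$. Replacing $(a,\eta)$ by $(ah^2,\eta/h)$ amounts to rescaling $v$. The class $\beta$ determines $b$ up to a norm from $L[\sqrt a]$, and multiplying $u+v\sqrt a$ by a unit of $L[\sqrt a]$ preserves the relative form $du/v=\sqrt a\,\dlog(u+v\sqrt a)$. So the triple depends only on the datum.

The residue of $\omega$ along a component $S$ of $\{w=0\}$ is $\pm\sqrt\theta$. The index one cover of $(Z,B_Z)$ is a log Calabi--Yau model of $\omega_S$ over $Z$, of coregularity zero. By Theorem~\ref{thm:extension} and (F1), $\omega$ has a log Calabi--Yau model over $Z$ and lies in $\mathcal{C}$.

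Conversely, let $L$ be a conic structure. The polar divisor of $\omega$ on the conic is reduced of degree two. So we can write the conic as $u^2-av^2=bw^2$ with the poles along $w=0$, and then $\omega$ has the form \eqref{eq:conic}. The square $\theta$ of the residue and the class $\beta$ of the conic are intrinsic. It remains to find a model of $L$ on which $B_Z:=-\frac12\dv\theta$ is a log Calabi--Yau boundary of coregularity zero.

By (F1), $\omega_S$ has a log Calabi--Yau model $S_0$ of coregularity zero. If $a$ is a square, take $Z=S_0$. Otherwise, let $\sigma$ be the involution of $L(\sqrt a)$ over $L$. Take a log resolution $S_1\to S_0$ on which $\sigma$ is regular. By Lemma~\ref{lem:contract}, we can contract $B_{S_1}^-$ over $S_0$. This curve is $\sigma$-invariant, so $\sigma$ acts on the resulting log Calabi--Yau surface. By the Hurwitz formula, the quotient is the required $Z$.
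\end{proof}

For a smooth projective model $W$ of $L$, we put $B_W:=-\frac12\dv_W\theta$, and we let $D_W$ be the reduced ramification curve of $\beta$. A \emph{pencil} is a subfield $\cc(t)\subset L$ with $L=\cc(t,x)$ for some $x$. Its \emph{degree} is $(B_W^++D_W)\cdot\Gamma$, where $\Gamma$ is a fiber on any model $W$ on which $t$ is a morphism. Since $B_W\cdot\Gamma=2$, a light pencil has degree at most nine.

\begin{lemma}\label{lem:light}
A subfield $L_0$ of a conic structure $L$ is a surface structure if and only if it is a light pencil.
\end{lemma}

\begin{proof}
Let $L_0$ be a surface structure, with surface $V$. The curve over $L_0$ with function field $L$ is geometrically rational, so $L_0$ is a pencil by Tsen's theorem. The divisor $S$ is an lc place of $(V,B_V)$. By adjunction, $\omega_S$ has no zeros on the generic fiber of $S$ over $L_0$. Hence $B_W^-\cdot\Gamma=0$. A relatively minimal conic bundle model of $F$ over $\pp^1_{L_0}$ has $D_W\cdot\Gamma$ singular fibers. As $V$ contracts to a minimal surface with $K^2>0$, (F5) gives $D_W\cdot\Gamma\leq 7$.

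Conversely, let $L_0$ be light. At each point of $\pp^1_{L_0}$ we have $\ord\theta\in\{0,-1,-2\}$. We may change $a$ and $b$ by squares, and replace $b$ by $-ab$. So we can arrange locally that $(\ord a,\ord b)$ is $(0,0)$, $(1,0)$, or $(0,1)$. These local equations glue to a smooth conic bundle surface. The integer $\ord(a\eta)=\frac12(\ord\theta+\ord a)$ is at most zero, so $\omega$ has no zeros on this surface by \eqref{eq:divisor}. Its relatively minimal model has $K^2=8-D_W\cdot\Gamma>0$.
\end{proof}

\begin{proposition}\label{prop:pencils}
Fix $d\geq 2$. Consider the quadruples $(F,\omega,L,L_1)$ in which $L$ is a conic structure, $L_1\subset L$ is a pencil of degree at most $d$, and $L$ has another pencil of degree at most $d$. They form a bounded set.
\end{proposition}

\begin{proof}
On every smooth projective model $W$ of $L$, put $\Phi_W:=\frac1d(B_W^++D_W)$. These divisors are compatible with push-forward. We argue in three steps.

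\medskip
\noindent\textit{Step 1:} We show that $(K_W+\Phi_W)\cdot C\geq 0$ for every smooth rational curve $C$ with $C^2\leq -2$.
\medskip

We have $K_W\cdot C\geq 0$, and $K_W+\Phi_W$ is a convex combination of $K_W$, $K_W+D_W$, and $K_W+B_W^+$. The last two are non-negative on $C$ unless $C$ lies in $D_W$ or in $B_W^+$, respectively, so we treat these two cases.

If $C\subset D_W$, the residue of $\beta$ along $C$ is a connected double cover of $\pp^1$, so it has at least two branch points. By the reciprocity law of \cite[\S 3]{AM72}, each of them lies on another component of $D_W$. Thus $(K_W+D_W)\cdot C=-2+(D_W-C)\cdot C\geq 0$. If $C\subset B_W^+$, then $(K_W+B_W^+)\cdot C=B_W^-\cdot C\geq 0$.

\medskip
\noindent\textit{Step 2:} We show that $L_1$ is a ruling of a Hirzebruch surface $\mathbb{F}_0$ or $\mathbb{F}_1$ on which $\dv\theta$ and the ramification of $\beta$ have bounded degree.
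\medskip

Choose $W$ on which both pencils are morphisms, with fibers $\Gamma_1$ and $\Gamma_2$. We have $(K_W+\Phi_W)\cdot\Gamma_i\leq -1$ and $\Gamma_1\cdot\Gamma_2>0$. So there is $\lambda>0$ such that
\[
G:=K_W+\Phi_W+\lambda\Gamma_2
\]
satisfies $G\cdot\Gamma_1=0$. Note that $G\cdot\Gamma_2<0$.

Consider a reducible fiber of the first pencil. It contains a $(-1)$-curve, and $G$ is non-negative on all its components that are not $(-1)$-curves, by Step 1. Hence it contains a $(-1)$-curve $C$ with $G\cdot C\leq 0$. We contract $C$. The push-forward of $\Gamma_2$ is still nef, so we can repeat the argument. We arrive at a morphism $g\colon W\to\mathbb{F}_e$ with
\[
G=g^*g_*G+E,\qquad E\geq 0,\qquad g_*G\equiv\mu\Gamma_1.
\]
Intersecting with $\Gamma_2$ gives $\mu<0$. Therefore, on $\mathbb{F}_e$ the divisor
\[
-(K+\Phi)\equiv\lambda\,g_*\Gamma_2-\mu\Gamma_1
\]
is nef, and it is positive on the minimal section. By Step 1 we get $e\leq 1$. Nefness bounds the degrees of $B^+$ and $D$, and hence that of $B^-\equiv K+B^+$.

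\medskip
\noindent\textit{Step 3:} We bound the equation \eqref{eq:conic}.
\medskip

By Step 2, we can choose $a$ and $\eta$ of bounded degree. If $a$ is a square, take $b=1$. Otherwise, the double covers $\nu\colon S\to\mathbb{F}_e$ defined by $\sqrt a$ form a bounded family, and they are rational by (F1) and (F2). Rationality of surfaces is invariant under smooth deformation, so we may spread out a rational parametrization. We obtain an open set
\[
Z^\circ=\mathbb{A}^2\setminus\{f_1\cdots f_r=0\}\subset\mathbb{F}_e,
\]
with $f_i$ irreducible and $\sum\deg f_i$ bounded, such that $a$ is a unit on $Z^\circ$, the class $\beta$ is unramified on $Z^\circ$, and $\nu^{-1}(Z^\circ)$ is isomorphic to an open subset of $\mathbb{A}^2$.

Write $\beta=(a,b)$. If $b$ has odd order along a curve in $Z^\circ$, then $a$ is a square on that curve, so the curve splits in $S$. Twice any curve is also a push-forward from $S$. Hence the divisor of $b$ on $Z^\circ$ is the push-forward of a divisor on $\nu^{-1}(Z^\circ)$, and the latter divisor is principal. After dividing by a norm, $b$ is a unit on $Z^\circ$. After dividing by a square, it is a product of distinct $f_i$. Thus $b$ has bounded degree.
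\end{proof}

\section{Classification of log Calabi--Yau 3-folds}

In this section, we prove the classification and construct the canonical fibration.

\begin{proof}[Proof of Theorems~\ref{thm:classification} and~\ref{thm:fibration}]
We proceed in five steps. The first one realizes the data, the next three prove rigidity, and the last one concludes.

\medskip
\noindent\textit{Step 1:} We show that every datum defines a class in $\mathcal{C}$, and that every structure is contained in the base field of a Mori model.
\medskip

Let $(V,\omega)$ be a surface datum and let $S$ be the component in Definition~\ref{def:surface-datum}(2). The algebraic closure of $\cc(t)$ in $\cc(S)$ is the function field of a rational curve. By adjunction, $\omega_S$ has no zeros on the generic fiber over this curve. By the last statement of Lemma~\ref{lem:choice}, $\omega_S$ has a log Calabi--Yau model over this curve, and hence over $\pp^1$. By Theorem~\ref{thm:extension} and (F1), $\omega$ lies in $\mathcal{C}$ and has a log Calabi--Yau model over $\pp^1$. For conic data, the same conclusion over $Z$ is Lemma~\ref{lem:conic}.

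In both cases, we pass to a terminal $\qq$-factorial model and run a $K$-MMP over the base. The general fiber is uniruled, so we reach a Mori model over the base.

\medskip
\noindent\textit{Step 2:} We define the exceptional set.
\medskip

Let $\mathcal{B}_0$ be the bounded set of Lemma~\ref{lem:links}. The bases of the conic structures in $\mathcal{B}_0$ are rational surfaces. Spreading out birational maps to $\pp^1\times\pp^1$, we find $d\geq 9$ such that each of these structures has two distinct pencils of degree at most $d$. Let $\mathcal{B}_1$ be the set of triples $(F,\omega,L_1)$ arising in Proposition~\ref{prop:pencils} for this $d$. Then $\mathcal{B}:=\mathcal{B}_0\cup\mathcal{B}_1$ is bounded.

\medskip
\noindent\textit{Step 3:} Let $L$ be a surface structure with $(F,\omega,L)\notin\mathcal{B}$. We show that $L$ lies in the base field of every Mori model, and that it is the only surface structure.
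\medskip

Let $X\to Z$ be a Mori model with $L\subset\cc(Z)$. First, $L$ is the only surface structure contained in $\cc(Z)$. If $Z$ is a curve, this holds because structures are algebraically closed in $F$. If $Z$ is a surface, a second one would give two pencils of degree at most nine by Lemma~\ref{lem:light}, and so $(F,\omega,L)\in\mathcal{B}_1$.

Now take a link from $X\to Z$ to $X'\to Z'$ with base $T$. If $\dim T=2$, then $\cc(Z')=\cc(Z)\supset L$. If $\dim T=1$, then $\cc(T)$ is a surface structure by Lemma~\ref{lem:links}, so $L=\cc(T)\subset\cc(Z')$.

Suppose $\dim T=0$. Then $(F,\omega,\cc(Z))\in\mathcal{B}_0$, so $Z$ cannot be a curve. Thus $\cc(Z)$ is a conic structure with two pencils of degree at most $d$. One of them differs from $L$, and $L$ has degree at most nine. This gives $(F,\omega,L)\in\mathcal{B}_1$, a contradiction.

By Step 1, (F3), and induction on the number of links, $L$ lies in every base field. Any other surface structure lies in some base field by Step 1, so it equals $L$.

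\medskip
\noindent\textit{Step 4:} Let $L$ be a primitive conic structure with $(F,\omega,L)\notin\mathcal{B}$. We show that $L$ is the base field of every Mori model, and that it is the only structure.
\medskip

Take a link starting from a Mori model with base field $L$. Its base is not a point, as $(F,\omega,L)\notin\mathcal{B}_0$. It is not a curve, as Lemmas~\ref{lem:links} and~\ref{lem:light} would then give a light pencil. So the link preserves $L$, and by (F3) all base fields equal $L$. By Step 1, every structure is contained in $L$. By Lemma~\ref{lem:light}, it is equal to $L$.

\medskip
\noindent\textit{Step 5:} We finish the proof.
\medskip

Call a structure \emph{minimal} if it is a surface structure or a primitive conic structure. By Lemma~\ref{lem:conic} and Step 1, the data in Theorem~\ref{thm:classification} are the isomorphism classes of triples $(F,\omega,L)$ with $L$ minimal.

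If such a triple is not in $\mathcal{B}$, then $L$ is the only minimal structure of $(F,\omega)$. In the conic case, this is Step 4. In the surface case, Step 3 shows that $L$ is the only surface structure and that every conic structure contains $L$, and hence is not primitive. So the class of this datum has no other preimage.

By Lemma~\ref{lem:light}, every structure contains a minimal one. So a class outside the image has a Mori model over a point, and these classes are bounded by (F4). We remove from the left side the data in $\mathcal{B}$. We remove from $\mathcal{C}$ their images and the classes outside the image. What remains is a bijection.

For the remaining classes, $L$ lies in every base field. Since $L$ is unique, it is preserved by every automorphism of $F$ that preserves $\omega$ up to a scalar.
\end{proof}

\section{Computing the birational complexity}

In this section, we use the canonical fibration to decide between the values two and three.

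\begin{proof}[Proof of Theorem~\ref{thm:complexity}]
Assume that the datum is not in $\mathcal{B}$. By Steps 3 and 4 above and (F5), every Mori model has base field $L=\cc(Z)$. In particular, $\pp^3$ is not a Mori model, so $c_{\rm bir}\neq 0$ by \cite[Theorem 1.6]{MM24}. By \cite[Theorems 1.2 and 1.3]{Mor24}, we have $c_{\rm bir}\in\{2,3\}$, and in the first case some log Calabi--Yau model has a crepant contraction to $(\pp^1,\Sigma^1)$.

Assume $c_{\rm bir}=2$, and take such a contraction. There are lc places over $0$ and over $\infty$, which we extract on a dlt model. By (F2), the boundary has a horizontal component, so the general fiber is uniruled. A $K$-MMP over $\pp^1$ on a terminal model gives a Mori model $X'\to Z'\to\pp^1$, and $\cc(Z')=L$. If $Z$ is a curve, we conclude that $(Z,B_Z)=(\pp^1,\Sigma^1)$.

If $Z$ is a surface, Lemma~\ref{lem:threshold} and the Hurwitz formula show that $\gamma(\omega,P)$ is the log discrepancy of $P$ for $(Z,B_Z)$. Each prime divisor $P\subset Z'$ is dominated by a divisor of $X'$, so $\gamma(\omega,P)\leq 1$. Thus $Z'$ is a log Calabi--Yau model of $(Z,B_Z)$. It has lc places over $0$ and $\infty$, so it contracts crepantly to $(\pp^1,\Sigma^1)$.

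Conversely, assume that $t\colon(Z,B_Z)\to(\pp^1,\Sigma^1)$ is a crepant contraction. We claim that, after changing the model, $t$ is a unit on $Z^\circ:=Z\setminus\lfloor B_Z\rfloor$ and $\Cl(Z^\circ)_\qq=0$. This is clear for a curve. For a surface, take a smooth dlt log Calabi--Yau model that contains lc places over $0$ and $\infty$. By (F2), $\lfloor B_Z\rfloor$ has a horizontal component, so $t$ is a ruling. Contract all but one component of each fiber, keeping an lc place over $0$ and over $\infty$. The result is projective of Picard rank two, with rational singularities, and the claim follows.

Let $V$ be the generic fiber of the datum. It has Picard rank one and $B_V\neq 0$, so $\Cl(V\setminus B_V)_\qq=0$. We apply Lemma~\ref{lem:choice}, taking for $E_P$ an lc place whenever $P\subset\lfloor B_Z\rfloor$. This is possible by the definition of $B_Z$ for a curve, and by \eqref{eq:choice} for a surface.

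On the resulting model, $t$ is a unit on $U=X\setminus B_X$, and $\Cl(U)_\qq$ is generated by the $E_P$ with $P\not\subset\lfloor B_Z\rfloor$. If a multiple of $P$ is the divisor of a function $h$ on $Z^\circ$, then the divisor of $h$ on $U$ is a positive multiple of $E_P|_U$. So $\Cl(U)_\qq=0$, and \eqref{eq:complexity} gives $c(X,B_X)\leq 2$.
\end{proof}

\section{Pairs of birational complexity zero}\label{sec:zero}

In this section, we prove Theorem~\ref{thm:efm}. We first recall two definitions from \cite{EFM24}. For a crepant birational map $\phi\colon(\pp^n,\Sigma^n)\dashrightarrow(X,B)$, let $H_\phi\subset\Gm^n$ be the reduced divisorial part of its exceptional locus. The \emph{torus exceptional degree} $\mathcal{T}(X,B)$ is the minimum of $\deg H_\phi$ over all such maps. A set of projective varieties is \emph{affinely bounded} if each member has a nonempty affine open subset isomorphic to a fiber of one family of finite type.

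Both constructions use $Z=\pp^1_t\times\pp^1_z$ with
\begin{equation}\label{eq:base}
a=t^2-4,\qquad a\eta=dt\wedge\dlog z,\qquad B_Z=\{t=\infty\}+\{z=0,\infty\}+\tfrac12\{t=\pm2\}.
\end{equation}
Let $b(t,z)$ be a polynomial of even degree in each variable, prime to $az$. We homogenize $a$ and $b$, and we let $\pi\colon X_b\to Z$ be the conic bundle $u^2-av^2=bw^2$ in the appropriate split $\pp^2$-bundle. The morphism $\pi$ is flat, and it is smooth outside a subset of codimension two in $X_b$. So $X_b$ is normal. By \eqref{eq:divisor}, the form \eqref{eq:conic} has divisor $-B_b$, where
\[
B_b=\{w=0\}+\pi^*\lfloor B_Z\rfloor.
\]
With $x=u+tv$ and $y=2v$ we have, up to a scalar,
\begin{gather*}
X_b\setminus B_b=\{x^2-txy+y^2=b\}\subset\mathbb{A}^3\times\Gm,\\
\omega=\operatorname{Res}\frac{dx\wedge dy\wedge dt\wedge\dlog z}{x^2-txy+y^2-b}.
\end{gather*}
For $b=1$ we solve for $t$ and find $\omega=\pm\dlog x\wedge\dlog y\wedge\dlog z$. Whenever $\omega$ is birational to this form, it is lc, and $(X_b,B_b)$ is a log Calabi--Yau pair of index one and birational complexity zero.

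\begin{proof}[Proof of Theorem~\ref{thm:efm}]
The first step disproves both conjectures. The other three treat the smooth case.

\medskip
\noindent\textit{Step 1:} We construct pairs whose smooth loci have large Brauer groups.
\medskip

Choose distinct $\lambda_1,\dots,\lambda_m\neq\pm2$, and put
\[
c_j=z^2-(t^2-4)(t-\lambda_j),\qquad b=(c_1\cdots c_m)^2.
\]
As $b$ is a square, rescaling $u$ and $v$ shows that $(X_b,B_b)$ is crepant birational to $(X_1,B_1)$. So it has birational complexity zero.

Consider the classes $\beta_j=(a,c_j)\in\Br(\cc(Z))$. The function $c_j$ restricts to a square on $\{t=\pm2\}$. The function $a$ is a square in the completion along $\{t=\infty\}$. Both functions have even order along $\{z=\infty\}$. So $\beta_j$ can ramify only along the curve $C_j=\{c_j=0\}$, which has geometric genus one. It does ramify there, since $a$ equals $t-\lambda_j$ modulo squares on $C_j$, and this is not a square. Hence the $\beta_j$ are linearly independent over $\zz/2$. They stay independent in $\Br(\cc(X_b))$, because $\cc(X_b)$ is purely transcendental over $\cc(Z)$.

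Every prime divisor of $X_b$ dominates $Z$ or a curve in $Z$. On the divisor over $C_j$ we have $a=(u/v)^2$. Thus $\pi^*\beta_j$ has no residue on $X_b$. By purity, $(\zz/2)^m\subset\Br(U)$ for every smooth nonempty open set $U\subset X_b$. The Kummer sequence then gives
\begin{equation}\label{eq:brauer}
\dim H^2(U,\zz/2)\geq m.
\end{equation}
The same holds for the product of $(X_b,B_b)$ with $(\pp^{n-3},\Sigma^{n-3})$.

The smooth loci of the fibers of a family of finite type have bounded Betti numbers with $\zz/2$ coefficients. So these varieties are not affinely bounded. For any $\phi$ as above, $\Gm^n\setminus H_\phi$ agrees with some such $U$ up to a subset of codimension at least two. Hence it also satisfies \eqref{eq:brauer}, and $\mathcal{T}\to\infty$ as $m\to\infty$.

\medskip
\noindent\textit{Step 2:} We construct smooth pairs of birational complexity zero.
\medskip

Let $b=z^2+p(t)z+1$, with $p$ general of even degree $m\geq 8$. The curve $\{b=0\}\subset Z$ is smooth and transversal to $\{a=0\}$. So $X_b$ is smooth, and $X_b\setminus B_b$ is affine.

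Substitute $x=1+z\xi$ and $y=z\zeta$, and put $r=\xi^2-t\xi\zeta+\zeta^2-1$. Then
\[
x^2-txy+y^2-b=z\,\big(zr+2\xi-t\zeta-p(t)\big).
\]
Solving for $z$ gives $\cc(X_b)=\cc(\xi,\zeta,t)=\cc(\xi,\zeta,r)$, and
\[
\omega=\pm\frac{d\xi\wedge d\zeta\wedge dt}{r}=\pm\dlog\xi\wedge\dlog\zeta\wedge\dlog r.
\]

\medskip
\noindent\textit{Step 3:} Assume $\mathcal{T}(X_b,B_b)\leq e$. We find a smooth projective model $W$ on which $z$ is a morphism, smooth outside a number of fibers bounded in terms of $e$.
\medskip

Take $\phi$ with $\deg H_\phi\leq e$, and put $U=\Gm^3\setminus H_\phi$. The prime divisors of $U$ have log discrepancy one, so they are divisors of $X_b\setminus B_b$. Hence $z$ is a unit on $U$. The varieties $U$ have simple normal crossing compactifications $\overline{U}$ in a bounded family. The logarithmic $1$-forms on them also form a family of finite type.

For each open stratum $Y\subset\overline{U}$ along which $z$ is a unit, including $U$ itself, consider the zero locus of the restriction of $\dlog z$ to $Y$. The number of its connected components is bounded in terms of $e$, and $z$ is constant on each of them. Let $\Lambda\subset\pp^1$ consist of these values together with $0$ and $\infty$.

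Let $W\to\overline{U}$ be a smooth toroidal modification on which $z$ is a morphism. Take a point of $W$ with $z\notin\Lambda$. Its open stratum $Y'$ is a torus bundle over an open stratum $Y$ of $\overline{U}$. Near $Y$, the function $z$ is a unit times a monomial in the equations of the boundary. If the monomial is trivial, then $z|_Y$ is submersive at the image point, by the choice of $\Lambda$. Otherwise, $z$ is a multiple of a nontrivial character on each fiber of $Y'\to Y$. In both cases $z|_{Y'}$ is submersive at our point. So $z\colon W\to\pp^1$ is smooth over $\pp^1\setminus\Lambda$.

\medskip
\noindent\textit{Step 4:} We show that $|\Lambda|\geq m-1$, which bounds $m$ in terms of $e$.
\medskip

Over $\cc(z)$, the field $\cc(X_b)$ is that of a conic bundle over $\pp^1_t$ with class $(a,b)$. This class ramifies at the $m$ roots of $b$, because $a$ has simple zeros on the curve $\{b=0\}$. By (F5), the generic fiber of $W\to\pp^1$ contracts to a conic bundle with singular fibers over these roots. The components of those fibers have distinct classes in the geometric Picard group.

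By Step 3, the Galois action on this group is unramified outside $\Lambda$. So the cover $\{b=0\}\to\pp^1_z$ is unramified outside $\Lambda$. But it branches wherever $-z-z^{-1}$ is one of the $m-1$ critical values of $p$.
\end{proof}

\section{Examples and questions}

In this section, we exhibit unbounded sets of classes of birational complexity two and three, and we pose some questions.

\begin{example}\label{ex:two}
Take the base \eqref{eq:base} and $\beta=(a,b)$, with $b$ general of bidegree $(m,m)$ and $m\geq 8$ even. The smooth curve $C=\{b=0\}$ lies in the ramification of $\beta$. The divisor $4K_Z+C$ is effective. As $C$ is smooth, this remains true on every smooth blow-up when $C$ is replaced by its strict transform. So every pencil of rational curves meets $C$ in at least eight points, and the datum is primitive.

The genus of $C$ tends to infinity with $m$, so these data are unbounded. For $m\gg 0$ the field $\cc(Z)$ is the base field of every Mori model. Running an MMP in families, we see that the classes are unbounded as well. They have $c_{\rm bir}=2$, by Theorem~\ref{thm:complexity} applied to the projection to $\pp^1_z$.
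\end{example}

\begin{example}
Take $Z=\pp^2$ and $B_Z=\ell+\frac12Q$, where $Q=\{a=0\}$ is a smooth quartic and $\ell$ is a general tangent line. This pair has coregularity zero. Let $\beta=(a,b)$, with $b$ general of even degree $m\geq 12$. As above, the data are primitive and unbounded.

Suppose that a model of $(Z,B_Z)$ had a crepant contraction to $(\pp^1,\Sigma^1)$. By (F2), a general fiber would be rational and would meet the reduced part of the boundary. It would then meet $Q$ in at most two points. This is impossible, since $Q$ has genus three and is not hyperelliptic. So $c_{\rm bir}=3$ for $m\gg 0$.
\end{example}

\begin{example}
Let $V\subset\pp(2,3,1,1)$ be a smooth del Pezzo surface
\[
y^2+xyz=x^3+w\big(f_3(z,w)\,x+f_5(z,w)\big),
\]
where $f_3$ and $f_5$ are forms of degrees $3$ and $5$ with arbitrary coefficients in $\cc(t)$. The curve $B_V=\{w=0\}$ is a constant nodal cubic. The wedge product of $\dlog t$ with the Poincar\'e residue form with poles along $B_V$ is a surface datum. So the total space of $V$ is birational to a log Calabi--Yau pair of coregularity zero, however large the degrees of the coefficients are. If $V$ has Picard rank one, then $c_{\rm bir}=2$ outside a bounded set.
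\end{example}

The first question concerns the part of $\mathcal{C}$ that Theorem~\ref{thm:classification} leaves open.

\begin{question}
Is crepant birational equivalence a constructible relation on each bounded family of log Calabi--Yau pairs of index one and coregularity zero?
\end{question}

\begin{question}
In dimension $n\geq 4$, does every pair of index one and coregularity zero, outside a bounded set of classes, have a fibration preserved by all its crepant birational self-maps?
\end{question}

The varieties in Step 1 of the proof of Theorem~\ref{thm:efm} are singular in codimension two, and the argument depends on this.

\begin{question}
Are the smooth $3$-folds underlying pairs of index one and birational complexity zero affinely bounded?
\end{question}

\begin{thebibliography}{KMMT00}

\bibitem[ACM23]{ACM23} C. Araujo, A. Corti, and A. Massarenti, \emph{Birational geometry of Calabi--Yau pairs and 3-dimensional Cremona transformations}, preprint, 2023.

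\bibitem[AM72]{AM72} M. Artin and D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972).

\bibitem[Bir12]{Bir12} C. Birkar, \emph{Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

\bibitem[CI05]{CI05} D. Chan and C. Ingalls, \emph{The minimal model program for orders over surfaces}, Invent. Math. 161 (2005).

\bibitem[CK16]{CK16} A. Corti and A.-S. Kaloghiros, \emph{The Sarkisov program for Mori fibred Calabi--Yau pairs}, Algebr. Geom. 3 (2016).

\bibitem[Duc24]{Duc24} T. Ducat, \emph{Quartic surfaces up to volume preserving equivalence}, Selecta Math. 30 (2024).

\bibitem[EFM24]{EFM24} J. Enwright, F. Figueroa, and J. Moraga, \emph{Log Calabi--Yau pairs of birational complexity zero}, arXiv:2404.05878.

\bibitem[FG14]{FG14} O. Fujino and Y. Gongyo, \emph{On the moduli b-divisors of lc-trivial fibrations}, Ann. Inst. Fourier 64 (2014).

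\bibitem[GHK15]{GHK15} M. Gross, P. Hacking, and S. Keel, \emph{Mirror symmetry for log Calabi--Yau surfaces I}, Publ. Math. IH\'ES 122 (2015).

\bibitem[HJ22]{HJ22} J. Han and C. Jiang, \emph{Birational boundedness of rationally connected log Calabi--Yau pairs with fixed index}, arXiv:2204.04946.

\bibitem[Isk96]{Isk96} V. A. Iskovskikh, \emph{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys 51 (1996).

\bibitem[Kal20]{Kal20} A.-S. Kaloghiros, \emph{Some examples of Calabi--Yau pairs with maximal intersection and no toric model}, in: Birational Geometry and Moduli Spaces, Springer, 2020.

\bibitem[KMM94]{KMM94} S. Keel, K. Matsuki, and J. McKernan, \emph{Log abundance theorem for threefolds}, Duke Math. J. 75 (1994).

\bibitem[KMMT00]{KMMT00} J. Koll\'ar, Y. Miyaoka, S. Mori, and H. Takagi, \emph{Boundedness of canonical $\qq$-Fano 3-folds}, Proc. Japan Acad. Ser. A 76 (2000).

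\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the Minimal Model Program}, Cambridge University Press, 2013.

\bibitem[KX16]{KX16} J. Koll\'ar and C. Xu, \emph{The dual complex of Calabi--Yau pairs}, Invent. Math. 205 (2016).

\bibitem[LMV24]{LMV24} K. Loginov, J. Moraga, and A. Vasilkov, \emph{Toric models of smooth Fano threefolds}, preprint, 2024.

\bibitem[MM24]{MM24} M. Mauri and J. Moraga, \emph{Birational complexity and dual complexes}, arXiv:2402.10136.

\bibitem[Mor24]{Mor24} J. Moraga, \emph{Birational complexity of log Calabi--Yau 3-folds}, arXiv:2405.18516.

\bibitem[MY24]{MY24} J. Moraga and J. I. Y\'a\~nez, \emph{Calabi--Yau pairs of complexity two}, arXiv:2412.18830.

\bibitem[Nak04]{Nak04} N. Nakayama, \emph{Zariski-decomposition and Abundance}, MSJ Memoirs 14, 2004.

\bibitem[PS26]{PS26} Yu. Prokhorov and V. Shokurov, \emph{Tetragonal conic bundles}, arXiv:2611.09365.

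\bibitem[Sar82]{Sar82} V. G. Sarkisov, \emph{On conic bundle structures}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\end{thebibliography}

\end{document}
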